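\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{mydef}{Definition}[section]
\newtheorem{lem}[mydef]{Lemma}
\newtheorem{thm}[mydef]{Theorem}
\newtheorem{conjecture}[mydef]{Conjecture}
\newtheorem{cor}[mydef]{Corollary}
\newtheorem{question}[mydef]{Question}
\newtheorem{hypothesis}[mydef]{Hypothesis}
\newtheorem{defin}[mydef]{Definition}
\newtheorem{example}[mydef]{Example}
\newtheorem{remark}[mydef]{Remark}

\newcommand{\fct}[2]{{}^{#1}#2}
\newcommand{\ba}{\bar{a}}
\newcommand{\bb}{\bar{b}}
\newcommand{\bR}{\bar{R}}
\newcommand{\bS}{\bar{S}}
\newcommand{\seq}[1]{\langle #1 \rangle}
\newcommand{\rest}{\upharpoonright}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\LS}{\operatorname{LS}}
\newcommand{\Kset}{K_{\mathrm{set}}}
\newcommand{\Ftwo}{\mathbb{F}_2}

\title[The main gap in AECs]{Shelah's main gap in abstract elementary classes: two counterexamples}
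\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  The main result is the following theorem of ZFC:

  \begin{thm}\label{main-thm}
    Let $\theta = \beth_\theta$ be a beth fixed point with only countably many beth fixed points below it. There is an abstract elementary class (AEC) $K$ with $\LS (K) = \aleph_0$ whose number of models of size $\aleph_\alpha$ is, for every $\alpha \ge \theta$,
    $$
    I (K, \aleph_\alpha) = \min \left(2^{\aleph_\alpha}, \beth_\theta (|\alpha|)\right).
    $$
    Moreover $K$ has amalgamation, joint embedding, and no maximal models, is fully $(<\aleph_0)$-tame and short, and is stable in every infinite cardinal.
  \end{thm}

  Thus the main gap for AECs, with the bound $\beth_{(2^{\LS (K)})^+} (|\alpha|)$ on the structure side, is false under GCH. The construction codes relations so that they are erased as soon as a certain linear order becomes ill-founded. A related coding shows that, already for universal classes, the side of the gap on which a class falls is not absolute:

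  \begin{thm}\label{ch-thm}
    There is a universal $L_{\omega_1, \omega}$ sentence $\psi$ such that:
    \begin{enumerate}
      \item If $2^{\aleph_0} = \aleph_1$, then $I (\psi, \aleph_\alpha) \le 2^{|\alpha|}$ whenever $|\alpha| \ge 2^{\aleph_1}$.
      \item If $2^{\aleph_0} > \aleph_1$, then $I (\psi, \lambda) = 2^\lambda$ for all $\lambda \ge \aleph_2$.
    \end{enumerate}
  \end{thm}
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Shelah's main gap theorem \cite[Chapter XII]{shelahfobook} says that the number of models of a complete countable first-order theory $T$ is either maximal or grows slowly. Write $I (T, \lambda)$ for the number of models of size $\lambda$ up to isomorphism. Then either $I (T, \lambda) = 2^\lambda$ for every uncountable $\lambda$, or $I (T, \aleph_\alpha) < \beth_{\omega_1} (|\alpha| + \aleph_0)$ for every $\alpha > 0$. In the second case each model is assembled along a well-founded tree, and $\omega_1$ bounds the ranks of these trees. The reason for the bound is the undefinability of well-ordering: if there were trees of every countable rank there would be an ill-founded one, and this gives $2^\lambda$ models.

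Extending this theorem is a long-term goal of classification theory for abstract elementary classes (AECs). In an AEC $K$, the ordinal at which well-ordering stops being definable is at most $(2^{\LS (K)})^+$, and the expected statement is:

\begin{conjecture}[The main gap for AECs]\label{gap-conj}
  Let $K$ be an AEC and let $\delta := (2^{\LS (K)})^+$. One of the following holds:
  \begin{enumerate}
    \item\label{gap-1} $I (K, \lambda) = 2^\lambda$ for all high-enough $\lambda$.
    \item\label{gap-2} $I (K, \aleph_\alpha) \le \beth_\delta (|\alpha|)$ for all high-enough $\alpha$.
  \end{enumerate}
\end{conjecture}

The problem is due to Shelah; see \cite[Chapter N]{shelahaecbook}, \cite{grossberg2002}, and \cite{grle-decomp} for discussions\footnote{Formulations vary. One can prescribe the cardinal from which the dichotomy should hold, or ask only for $I (K, \lambda) \ge \lambda$ in (\ref{gap-1}). Neither change affects our counterexample. One can also leave the ordinal in (\ref{gap-2}) unspecified, and this does matter: see Question \ref{eventual-q}.}.

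\begin{remark}\label{arith-rmk}
  Like the first-order theorem, Conjecture \ref{gap-conj} has content only when cardinal exponentiation is not too wild. Suppose that $2^\kappa \ge \aleph_{\kappa^+}$ for every infinite $\kappa$, as happens in the model of Foreman and Woodin \cite{foreman-woodin}. Then $2^{\aleph_\alpha} \le \beth_2 (|\alpha|)$ for all infinite $\alpha$, so (\ref{gap-2}) holds for every AEC. A refutation must therefore make some assumption on cardinal arithmetic.
\end{remark}

Main gap theorems are known for excellent classes (Grossberg and Hart \cite{grha}) and for certain classes of submodels of a homogeneous structure (Hyttinen and Shelah \cite{hysh}, Grossberg and Lessmann \cite{grle-decomp}). Shelah has announced one for universal classes. As Vasey reports in \cite{vasey-part1}, only approximations \cite[Chapter V]{shelahaecbook2} have been published.

Much more is known about categoricity, the usual test question for the main gap. Vasey proved the eventual categoricity conjecture for universal classes \cite{vasey-part1, vasey-part2}, and obtained an explicit threshold for fully tame and short AECs with amalgamation and primes \cite{vasey-part1}. For arbitrary AECs, the conjecture was derived from large cardinals by Shelah and Vasey \cite{shvas}, and a recent preprint \cite{openai-categ} proves it in ZFC. The closest earlier result to ours is in the companion preprint \cite{openai-ch}: under the continuum hypothesis, there is an AEC with countable Löwenheim-Skolem-Tarski number that is categorical from $\beth_{(2^{\aleph_1})^+}$ on but not in the predicted threshold $\beth_{(2^{\aleph_0})^+}$. That class has a single model in every high-enough cardinal, so it satisfies Conjecture \ref{gap-conj}.

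Here we show that the bound predicted for the main gap is wrong by a wide margin, even if one assumes amalgamation, tameness, shortness, and stability. Theorem \ref{main-thm} computes in ZFC the spectrum of the examples, and it gives:

\textbf{Corollary \ref{gch-cor}.}
  Assume GCH. There is an AEC $K$ with $\LS (K) = \aleph_0$ such that $\beth_{(2^{\aleph_0})^+} (|\alpha|) < I (K, \aleph_\alpha) < \aleph_\alpha$ for unboundedly many $\alpha$. In particular, Conjecture \ref{gap-conj} fails.

The conjecture is not repaired by replacing $\delta$ with the Hanf number $\beth_\delta$, or with any finite iterate of $\kappa \mapsto \beth_{(2^\kappa)^+}$ starting from $\LS (K)$. All of these lie below the first beth fixed point.

The idea of the proof is as follows. Consider forests with a rank function into a linear order $P$ of bounded size. We would like to require that $P$ be a well-order, but an AEC cannot do this: if it allows long well-orders, it allows ill-founded orders too. So we allow them, and arrange that the forest \emph{cannot be recovered} when $P$ is ill-founded. To each pair of nodes we attach an inverse system of affine spaces over $\Ftwo$. It is of one kind if the pair is an edge and of another kind if it is not, and the two kinds are isomorphic exactly when $P$ has an infinite descending sequence. The ill-founded models are then so few that they do not affect the count. The procedure can be iterated: a well-order of type $\gamma$ bounds a set of size $\beth_\gamma$, on which we code another linear order, and so on.

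Two of the ingredients are classical. Coding by affine spaces with no distinguished point is the method of Hart and Shelah \cite{hs-example} and of Baldwin and Shelah \cite{non-locality}. Bounding the size of a set by ranking it like the cumulative hierarchy is Morley's \cite{morley-omitting}.

Theorem \ref{ch-thm} concerns another feature of the first-order theorem. There, the conditions that separate the two cases (superstable, NDOP, NOTOP, shallow) are absolute. For $L_{\omega_1, \omega}$, it is known that the existence of a model in a given \emph{small} uncountable cardinal need not be absolute \cite{fhk, milovich-souldatos}, whereas having arbitrarily large models is absolute. We show that the \emph{eventual} number of models of a fixed universal sentence can be switched between the two sides of the gap by forcing. Hence a main gap theorem for universal classes cannot have absolute dividing lines. The combinatorics here go back to Sierpi\'nski \cite{sierpinski} and are familiar from the construction of almost free abelian groups \cite{eklof-mekler}.

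We do not settle the weakest form of the main gap. All the classes built in this paper satisfy it.

\begin{question}\label{eventual-q}
  Does Conjecture \ref{gap-conj} hold if $\delta$ is replaced by some unspecified ordinal depending on $K$? Does it hold as stated for universal classes, or for sentences of $L_{\omega_1, \omega}$?
\end{question}

Here is the plan of the paper. Section \ref{inductive-sec} introduces the AECs we work with and shows that amalgamation, tameness, and stability can be added to them at the cost of one extra model. Section \ref{erase-sec} describes the coding. In Section \ref{scaffold-sec} we iterate it to reach large ordinals, and in Section \ref{spectrum-sec} we prove Theorem \ref{main-thm}. Section \ref{ch-sec} proves Theorem \ref{ch-thm} and can be read on its own.

The reader needs only the definitions of AECs and Galois types (see \cite{baldwinbook09}) and those of tameness and shortness (see \cite[Section 3]{vasey-part1}). None of the results surveyed above is used in the proofs. All structures are non-empty, and $\|M\|$ is the cardinality of $M$. As usual, $\beth_0 (\kappa) = \kappa$, $\beth_{\beta + 1} (\kappa) = 2^{\beth_\beta (\kappa)}$, suprema are taken at limits, and $\beth_\beta = \beth_\beta (\aleph_0)$.

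\section{AECs ordered by substructure}\label{inductive-sec}

\begin{defin}\label{inductive-def}
  A class of structures $K$ is \emph{inductive} if:
  \begin{enumerate}
    \item\label{ind-1} Its language $L (K)$ consists of countably many relation symbols of positive arity, and $K$ is closed under isomorphisms.
    \item\label{ind-2} The union of a $\subseteq$-increasing chain of members of $K$ is in $K$.
    \item\label{ind-3} If $M \in K$ and $A \subseteq M$, there is $M_0 \in K$ with $A \subseteq M_0 \subseteq M$ and $\|M_0\| \le |A| + \aleph_0$.
  \end{enumerate}
\end{defin}

\begin{remark}
  If $K$ is inductive, then $(K, \subseteq)$ is an AEC with $\LS (K) = \aleph_0$. Coherence and smoothness are automatic for the substructure relation. We identify $K$ with this AEC.
\end{remark}

\begin{example}\label{inductive-ex} \
  \begin{enumerate}
    \item The class $\Kset$ of non-empty sets, in the empty language, is inductive.
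    \item\label{ex-lomega} The class of models of an $L_{\omega_1, \omega}$ sentence becomes inductive once we replace its language by relation symbols for the formulas of a countable fragment containing the sentence.
    \item Let $K_n$, for $n$ in a non-empty countable set, be inductive classes. Make their languages disjoint and add unary predicates $Q_n$.
      \begin{enumerate}
        \item A member of the \emph{sum} $\sum_n K_n$ is a member of some $K_n$, with $Q_n$ holding everywhere and all the other new symbols empty.
        \item A member of the \emph{product} $\prod_n K_n$ is a disjoint union of structures $M_n \in K_n$, with $Q_n$ naming $M_n$.
      \end{enumerate}
      Both classes are inductive.
  \end{enumerate}
\end{example}

The next result will take care of the ``moreover'' part of Theorem \ref{main-thm}. It is also a first, very simple, instance of erasing a relation.

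\begin{thm}\label{ap-thm}
  Let $K$ be an inductive class. There is an inductive class $K^\circ$ such that:
  \begin{enumerate}
    \item $I (K^\circ, \lambda) = I (K, \lambda) + 1$ for every uncountable $\lambda$.
    \item $K^\circ$ has amalgamation, joint embedding, and no maximal models.
    \item $K^\circ$ is fully $(<\aleph_0)$-tame and short, and is stable in every infinite cardinal.
  \end{enumerate}
\end{thm}
\begin{proof}
  Adding an empty predicate if needed, assume that $L (K) \neq \emptyset$. For a non-empty set $X$, let $X^\bullet$ be the following structure. Its elements are the members of $X$, called \emph{points}, and one \emph{witness} $(R, \ba, i)$ for each $R \in L (K)$, each tuple $\ba$ from $X$ of the arity of $R$, and each $i < 2$. There is a predicate for the points. For each $R$ and $i$ there is a relation $W_{R, i} (\ba, z)$, which holds when $z = (R, \ba, i)$.

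  For $M \in K$ with universe $X$, let $M^\circ \subseteq X^\bullet$ consist of the points and of those $(R, \ba, i)$ for which $i$ is the truth value of $R (\ba)$ in $M$. Let $K^\circ$ be the class of isomorphic copies of the structures $M^\circ$ and $X^\bullet$.

  An embedding $f$ between two such structures sends points to points and sends $(R, \ba, i)$ to $(R, f (\ba), i)$. This has three consequences:
  \begin{itemize}
    \item Embeddings $M^\circ \to N^\circ$ correspond exactly to embeddings $M \to N$.
    \item No $X^\bullet$ embeds into any $N^\circ$.
    \item Any injection from the points of a member of $K^\circ$ into a set $X$ extends uniquely to an embedding into $X^\bullet$.
  \end{itemize}
  So a chain in $K^\circ$ either comes from a chain in $K$ or consists eventually of copies of structures $X^\bullet$. In both cases its union is in $K^\circ$. Clause (\ref{ind-3}) of Definition \ref{inductive-def} is inherited from $K$, and (1) is clear. For (2), amalgamate or jointly embed the sets of points inside a larger set $X$ and pass to $X^\bullet$.

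  It remains to prove (3). Say that the witness $(R, \ba, i)$ has \emph{label} $(R, i)$ and \emph{support} $\ba$. A point has a separate label and is its own support. Let $\bb_\ell$ be sequences of the same length in $N_\ell \in K^\circ$, $\ell = 1,2$. Consider the condition:
  \begin{itemize}
    \item[$(\ast)$] Corresponding entries of $\bb_1$ and $\bb_2$ have the same label, and matching their supports coordinate by coordinate defines a partial injection from the points of $N_1$ to those of $N_2$.
  \end{itemize}
  This is an equivalence relation, and it holds between a sequence and its image under an embedding. So it follows from equality of Galois types over the empty set. Conversely, if $(\ast)$ holds, inject the points of $N_1$ and $N_2$ into a set $X$ so that matched points have the same image. The induced embeddings into $X^\bullet$ identify $\bb_1$ with $\bb_2$.

  Now $(\ast)$ can be checked two entries at a time. Appending an enumeration of the base model to the sequences, we see that $K^\circ$ is fully $(<\aleph_0)$-tame and short. Finally, the Galois type of an element over $N \in K^\circ$ is determined by its label and by the equality type of its support over the points of $N$. There are at most $\|N\| + \aleph_0$ possibilities.
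\end{proof}

\begin{remark}
  By Example \ref{inductive-ex}.(\ref{ex-lomega}), a positive answer to the first part of Question \ref{eventual-q} for fully tame and short AECs with amalgamation would give a positive answer for all sentences of $L_{\omega_1, \omega}$.
\end{remark}

\section{Relations that can be erased}\label{erase-sec}

In the proof of Theorem \ref{ap-thm}, relations are erased by adding elements. We need a coding in which they can also be erased by merely taking the union of a chain.

\begin{defin}
  A \emph{key} for an inductive class $K$ is a countable (possibly empty) set $\Sigma$, each member of which is a set of quantifier-free $L (K)$-formulas in the variables $x_0, x_1, \ldots$ We say that $M \in K$ \emph{realizes} $\Sigma$ if some $p \in \Sigma$ is satisfied by an $\omega$-sequence from $M$. Otherwise, $M$ \emph{omits} $\Sigma$.
\end{defin}

If $M$ realizes $\Sigma$, so does every extension of $M$. The union of a chain of structures omitting $\Sigma$ may well realize it. Throughout this section, we assume:

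\begin{hypothesis} \
  \begin{enumerate}
    \item $K$ is an inductive class and $\Sigma$ is a key for $K$.
    \item $L_0$ is a finite set of binary relation symbols, disjoint from $L (K)$. We write $(M, \bR)$ for an expansion of $M \in K$ to $L (K) \cup L_0$.
  \end{enumerate}
\end{hypothesis}

We first turn the realization of $\Sigma$ into a problem of linear algebra.

\begin{defin}
  Let $M \in K$ and $n < \omega$.
  \begin{enumerate}
    \item $T_n (M)$ consists of:
      \begin{enumerate}
        \item The pairs $(p, \ba)$, where $p \in \Sigma$ and $\ba \in M^n$ satisfies every formula of $p$ whose variables are among $x_0, \ldots, x_{n - 1}$.
        \item The natural numbers\footnote{They are there only to ensure that $T_n (M)$ is not empty.} $m \ge n$.
      \end{enumerate}
    \item $\pi : T_{n + 1} (M) \to T_n (M)$ deletes the last entry of $\ba$ and fixes each number.
    \item $W_n (M)$ is the $\Ftwo$-vector space with basis $T_n (M)$. We view its elements as finite subsets of $T_n (M)$ and extend $\pi$ linearly.
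    \item For $e < 2$, $W_n^e (M)$ is the set of $w \in W_n (M)$ such that $|w| \equiv e \pmod 2$.
    \item An \emph{odd thread} for $M$ is a sequence $\seq{w_n : n < \omega}$ such that $w_n \in W_n^1 (M)$ and $\pi (w_{n + 1}) = w_n$ for all $n$.
  \end{enumerate}
\end{defin}

Note that $\pi$ preserves parity, and that $W_n^0 (M)$ acts simply transitively by addition on each of $W_n^0 (M)$ and $W_n^1 (M)$. An embedding $f: M \to N$ induces injections $T_n (M) \to T_n (N)$, hence linear injections $f_\ast : W_n (M) \to W_n (N)$. These commute with $\pi$.

\begin{lem}\label{thread-lem}
  There is an odd thread for $M$ if and only if $M$ realizes $\Sigma$.
\end{lem}
\begin{proof}
  If $\ba$ satisfies $p \in \Sigma$, let $w_n := \{(p, \ba \rest n)\}$. Conversely, let $\seq{w_n : n < \omega}$ be an odd thread. Then $w_0 \neq \emptyset$, and each member of $w_n$ has an odd number of preimages in $w_{n + 1}$. So we can pick $t_n \in w_n$ with $\pi (t_{n + 1}) = t_n$. No number belongs to every $T_n (M)$. Hence $t_n = (p, \ba \rest n)$ for a fixed $p \in \Sigma$ and a fixed $\omega$-sequence $\ba$, and $\ba$ satisfies $p$.
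\end{proof}

\begin{defin}\label{code-def}
  Given $(M, \bR)$, define a structure $M[\bR]$ as follows. Its universe is the disjoint union of:
  \begin{enumerate}
    \item The universe of $M$.
    \item For each $n < \omega$, a copy $G_n$ of $W_n^0 (M)$.
    \item For each $R \in L_0$, $a, b \in M$, and $n < \omega$, a \emph{fiber} $Y_n^R (a, b)$. It is a copy of $W_n^0 (M)$ if $R (a, b)$ holds, and a copy of $W_n^1 (M)$ if it does not.
  \end{enumerate}
  Its relations are:
  \begin{enumerate}
    \item[(a)] A predicate for $M$, and the $L (K)$-relations of $M$.
    \item[(b)] For $n, k < \omega$, the predicate ``$g \in G_n$ and $|g| = k$''.
    \item[(c)] For $n < \omega$ and $p \in \Sigma$, the relation ``$g \in G_n$ and $(p, \ba) \in g$'' between $\ba$ and $g$. For $m \ge n$, the predicate ``$g \in G_n$ and $m \in g$''.
    \item[(d)] For $R \in L_0$ and $n < \omega$, the relation ``$y \in Y_n^R (a, b)$'' between $a$, $b$, and $y$.
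    \item[(e)] The graphs of the actions $Y_n^R (a, b) \times G_n \to Y_n^R (a, b)$, $(y, g) \mapsto y + g$.
    \item[(f)] The graphs of the maps $\pi : Y_{n + 1}^R (a, b) \to Y_n^R (a, b)$.
  \end{enumerate}
\end{defin}

The language of $M[\bR]$ is countable, and $\|M[\bR]\| = \|M\| + \aleph_0$. The relations $\bR$ are \emph{not} in this language, and neither is the identification of a fiber with a subset of $W_n (M)$. We use that identification only for computations.

\begin{remark}\label{read-rmk}
  A \emph{thread of $Y^R (a, b)$} is a sequence of elements $y_n \in Y_n^R (a, b)$ with $\pi (y_{n + 1}) = y_n$. If $R (a, b)$ holds, the zero sequence is a thread. So by Lemma \ref{thread-lem}, $Y^R (a, b)$ has a thread if and only if $R (a, b)$ holds or $M$ realizes $\Sigma$.
\end{remark}

\begin{lem}\label{embed-lem}
  Let $F : M[\bR] \to N[\bS]$ be an embedding and let $f := F \rest M$.
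  \begin{enumerate}
    \item\label{embed-1} $f$ is an embedding of $M$ into $N$, and $F$ agrees with $f_\ast$ on each $G_n$.
    \item\label{embed-2} If $N$ omits $\Sigma$, then $f$ is an embedding of $(M, \bR)$ into $(N, \bS)$.
  \end{enumerate}
\end{lem}
\begin{proof}
  By (a), $f$ is an embedding. If $g \in G_n$, then $F (g)$ contains $f_\ast (g)$ by (c), and has the same finite size by (b). This proves (\ref{embed-1}).

  Fix $R \in L_0$ and $a, b \in M$. By (d), $F$ maps $Y_n^R (a, b)$ into $Y_n^R (f (a), f (b))$. By (e) and (\ref{embed-1}), $F (y + g) = F (y) + f_\ast (g)$. Thus
  $$
  w_n := F (y) + f_\ast (y) \in W_n (N)
  $$
  does not depend on the choice of $y \in Y_n^R (a, b)$. By (f), $\pi (w_{n + 1}) = w_n$. If $f$ changed the truth value of $R$ at $(a, b)$, then $F (y)$ and $f_\ast (y)$ would have opposite parities. So $\seq{w_n : n < \omega}$ would be an odd thread, and $N$ would realize $\Sigma$.
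\end{proof}

\begin{lem}\label{iso-lem}
  Let $M, N \in K$.
  \begin{enumerate}
    \item If $M$ omits $\Sigma$, then $M[\bR] \cong N[\bS]$ if and only if $(M, \bR) \cong (N, \bS)$.
    \item If $M$ realizes $\Sigma$, then $M[\bR] \cong N[\bS]$ if and only if $M \cong N$.
  \end{enumerate}
\end{lem}
\begin{proof}
  The left to right directions follow from Lemma \ref{embed-lem}, and the construction respects isomorphisms. So it is enough to see that $M[\bR] \cong M[\bS]$ when $M$ realizes $\Sigma$. Let $\seq{w_n : n < \omega}$ be an odd thread. On each fiber $Y_n^R (a, b)$ such that $\bR$ and $\bS$ disagree about $R (a, b)$, use the map $y \mapsto y + w_n$. Use the identity everywhere else. This bijection commutes with the actions and with $\pi$, so it is an isomorphism.
\end{proof}

The point of the coding is that the conditions imposed on $\bR$ need only be preserved by unions that omit $\Sigma$.

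\begin{defin}
  A class $K^+$ of structures $(M, \bR)$, where $M \in K$ omits $\Sigma$, is \emph{admissible} if:
  \begin{enumerate}
    \item It satisfies (\ref{ind-1}) and (\ref{ind-3}) of Definition \ref{inductive-def}.
    \item If $(M, \bR)$ is the union of a $\subseteq$-increasing chain in $K^+$ and $M$ omits $\Sigma$, then $(M, \bR) \in K^+$.
  \end{enumerate}
  In this case, $K[K^+]$ is the class of isomorphic copies of the structures $M[\bR]$ such that either $(M, \bR) \in K^+$, or $M \in K$ realizes $\Sigma$ and $\bR$ is arbitrary.
\end{defin}

\begin{thm}\label{erase-thm}
  If $K^+$ is admissible, then $K[K^+]$ is inductive.
\end{thm}
\begin{proof} \
  \begin{itemize}
    \item \underline{Small substructures}: Let $A \subseteq M[\bR]$. Each element of $M[\bR]$ is built from finitely many elements of $M$. Let $A_0 \subseteq M$ collect those used by members of $A$. If $(M, \bR) \in K^+$, pick a substructure $(M_0, \bR \rest M_0)$ in $K^+$ containing $A_0$. If $M$ realizes $\Sigma$, pick $M_0 \subseteq M$ in $K$ containing $A_0$ and a sequence that realizes a member of $\Sigma$. In both cases we can take $\|M_0\| \le |A| + \aleph_0$. Then $M_0[\bR \rest M_0]$ is a substructure of $M[\bR]$ that is as required.

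    \item \underline{Unions of chains}: Let $\seq{N_i : i < \delta}$ be increasing in $K[K^+]$, with union $N$. Let $M_i \in K$ be the part of $N_i$ named by the predicate in (a), and let $M := \bigcup_{i < \delta} M_i \in K$. For each $i$, fix an isomorphism $N_i \cong M_i[\bR_i]$ that is the identity on $M_i$. Here $(M_i, \bR_i) \in K^+$ if $M_i$ omits $\Sigma$. We do not assume that these isomorphisms cohere on the fibers.

      By Lemma \ref{embed-lem}.(\ref{embed-1}), they do cohere on $G_n$. So they identify the set $G_n$ of $N$ with $\bigcup_{i < \delta} W_n^0 (M_i) = W_n^0 (M)$, respecting (b) and (c). Each fiber of $N$ is an increasing union of fibers of the $N_i$. Hence $W_n^0 (M)$ acts on it simply transitively, and $\pi (y + g) = \pi (y) + \pi (g)$ holds in $N$.

      Given $R \in L_0$ and $a, b \in M$, let $i$ be least such that $a, b \in M_i$. Declare that $R (a, b)$ holds in $\bR$ if and only if it holds in $\bR_i$. Let $e$ be $0$ if it holds and $1$ otherwise. The isomorphism fixed at stage $i$ gives bijections $c_n$ from the fibers $Y_n^R (a, b)$ of $N_i$ onto $W_n^e (M_i)$. Extend them by
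      $$
      c_n (y + g) := c_n (y) + g \qquad (g \in W_n^0 (M)).
      $$
      By simple transitivity, this is a well-defined bijection from the fiber $Y_n^R (a, b)$ of $N$ onto $W_n^e (M)$. The extended maps commute with the actions and with $\pi$. Doing this for all $R$, $a$, and $b$ gives $N \cong M[\bR]$.

      If $M$ realizes $\Sigma$, we are done. Otherwise every $M_i$ omits $\Sigma$. By Lemma \ref{embed-lem}.(\ref{embed-2}), $\seq{(M_i, \bR_i) : i < \delta}$ is then an increasing chain in $K^+$. Its union is $(M, \bR)$, which is in $K^+$ by admissibility.
  \end{itemize}
\end{proof}

\section{Reaching large ordinals}\label{scaffold-sec}

We now build inductive classes with few models, in which every model that omits a key carries a canonical well-order.

\begin{defin}\label{scaffold-def}
  Let $\mu$ be an infinite cardinal. A \emph{scaffold bounded by $\mu$} is a triple $\s = (K, \Sigma, P)$ such that:
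  \begin{enumerate}
    \item $K$ is an inductive class and $\Sigma$ is a key for $K$.
    \item\label{scaffold-2} $P$ assigns to each $M \in K$ omitting $\Sigma$ a well-ordered set $P (M)$ whose underlying set is contained in $M$. The assignment respects isomorphisms.
    \item\label{scaffold-3} If $M \subseteq N$ are in $K$ and $N$ omits $\Sigma$, then $P (M) = P (N) \cap M$, with the induced order.
    \item\label{scaffold-4} Every $M \in K$ omitting $\Sigma$ has size at most $\mu$.
    \item\label{scaffold-5} For every ordinal $\alpha$, $K$ has at most $2^{|\alpha| + \mu}$ models of size at most $\aleph_\alpha$, up to isomorphism.
  \end{enumerate}
  We say that $\s$ \emph{reaches} the ordinal $\gamma$ if some $P (M)$ has order type at least $\gamma$.
\end{defin}

\begin{example}\label{base-ex}
  Let $K$ consist of the copies of the ordinal $\omega^2$, with each element named by its own predicate. With $\Sigma = \emptyset$ and the obvious $P$, this is a scaffold bounded by $\aleph_0$ that reaches $\omega^2$.
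\end{example}

A key for the factor $K_n$ of a product is regarded as a key for the product, by adding the formulas $Q_n (x_i)$, $i < \omega$, to each of its members.

\begin{lem}\label{limit-lem}
  For $n < \omega$, let $\s_n$ be a scaffold bounded by $\mu_n$ that reaches $\gamma_n$. Then there is a scaffold bounded by $\mu := \sup_n \mu_n$ that reaches $\sup_n \gamma_n$.
\end{lem}
\begin{proof}
  Write $\s_n = (K_n, \Sigma_n, P_n)$. Let $K := \prod_n K_n$ and $\Sigma := \bigcup_n \Sigma_n$. A model with factors $M_n$ omits $\Sigma$ exactly when each $M_n$ omits $\Sigma_n$. Assign to it the ordered sum $P_0 (M_0) + P_1 (M_1) + \cdots$. Clause (\ref{scaffold-5}) holds because $(2^{|\alpha| + \mu})^{\aleph_0} = 2^{|\alpha| + \mu}$. The other clauses are immediate.
\end{proof}

\begin{lem}\label{succ-lem}
  If there is a scaffold bounded by $\mu$ that reaches $\gamma \ge \omega^2$, then there is a scaffold bounded by $\beth_{\mu^+}$ that reaches the ordinal $\beth_\gamma + 1$.
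\end{lem}
\begin{proof}
  Let $(K, \Sigma, P)$ be the given scaffold and let $\mu' := \beth_{\mu^+}$. We apply Section \ref{erase-sec} to the class $K_1 := K \times \Kset$, the key $\Sigma$, and $L_0 := \{E, F, \prec\}$. Write the members of $K_1$ as $M \sqcup A$. Let $K^+$ consist of the $(M \sqcup A, E, F, \prec)$ such that $M$ omits $\Sigma$ and:
  \begin{enumerate}
    \item $F$ is the graph of a function from $A$ into $P (M)$.
    \item $E \subseteq A \times A$, and $a \mathrel{E} b$ implies $F (a) < F (b)$ in $P (M)$.
    \item $E$ is extensional: distinct elements of $A$ have distinct sets of $E$-predecessors.
    \item $\prec$ is a strict linear order on $A$.
  \end{enumerate}

  This class is admissible. For unions omitting $\Sigma$, use Definition \ref{scaffold-def}.(\ref{scaffold-3}). To find a small substructure containing a given set, first take a small non-empty $A_0 \subseteq A$ that contains its part in $A$ and is closed under witnesses to extensionality. Then take a small $M_0 \subseteq M$ in $K$ that contains $F[A_0]$ and its part in $M$. Clause (\ref{scaffold-3}) again shows that the result is in $K^+$. By Theorem \ref{erase-thm}, $K' := K_1[K^+]$ is inductive.

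  Let $\Sigma' := \{q\}$, where $q$ is the set of the following atomic conditions on the countably many variables $a_k$ and $y_{k, n}$, for $k, n < \omega$:
  $$
  a_k \in A, \qquad y_{k, n} \in Y_n^{\prec} (a_{k + 1}, a_k), \qquad \pi (y_{k, n + 1}) = y_{k, n}.
  $$
  Let $N = (M \sqcup A)[E, F, \prec]$ be in $K'$, and apply Remark \ref{read-rmk}. If $M$ realizes $\Sigma$, then every $Y^\prec (a, b)$ has a thread. As $A \neq \emptyset$, $N$ realizes $\Sigma'$. If $M$ omits $\Sigma$, then $N$ realizes $\Sigma'$ exactly when $\prec$ has an infinite descending sequence. Thus $N$ omits $\Sigma'$ if and only if $M$ omits $\Sigma$ and $\prec$ is a well-order. For such an $N$, let $P' (N) := (A, \prec)$. We check that $(K', \Sigma', P')$ is as desired.

  \begin{itemize}
    \item \underline{Clauses (\ref{scaffold-2}) and (\ref{scaffold-3})}: By Lemma \ref{embed-lem}.(\ref{embed-2}). In particular, $P'$ is well-defined on isomorphic copies of $N$.
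    \item \underline{Clause (\ref{scaffold-4})}: Let $(M \sqcup A, E, F, \prec) \in K^+$ and let $\beta < \mu^+$ be the order type of $P (M)$. The Mostowski collapse maps $(A, E)$ bijectively onto a subset of the level $V_\beta$ of the cumulative hierarchy. So $|A| \le \beth_\beta \le \mu'$. Hence \emph{every} member of $K^+$ has size at most $\mu'$, whether or not $\prec$ is a well-order.
    \item \underline{Clause (\ref{scaffold-5})}: By the previous item, at most $2^{\mu'}$ isomorphism types in $K'$ come from $K^+$. By Lemma \ref{iso-lem}, any other member of $K'$ is determined by the isomorphism type of $M$ and the cardinal $|A|$. In sizes at most $\aleph_\alpha$, this leaves at most $2^{|\alpha| + \mu} \cdot (|\alpha| + \aleph_0)$ possibilities.
    \item \underline{Reaching $\beth_\gamma + 1$}: Pick $M$ such that $P (M)$ has order type at least $\gamma$. Let $(A, E) := (V_\gamma, \in)$, and let $F$ send a set of rank $\beta$ to the $\beta$th element of $P (M)$. Since $\gamma \ge \omega^2$, $|A| = \beth_\gamma$. So we can let $\prec$ have order type $\beth_\gamma + 1$.
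  \end{itemize}
\end{proof}

Let $\seq{\theta_\xi : \xi < \omega_1}$ list the first $\omega_1$ beth fixed points in increasing order. This sequence is continuous, and each $\theta_\xi$ is a limit cardinal of cofinality $\omega$.

\begin{thm}\label{reach-thm}
  Let $\xi < \omega_1$. Every $\gamma < \theta_\xi$ is reached by a scaffold bounded by some $\mu < \theta_\xi$.
\end{thm}
\begin{proof}
  By induction on $\xi$. The limit case holds by continuity. If $\xi = 0$, let $\gamma_0 := \omega^2$ and $\mu_0 := \aleph_0$. If $\xi = \zeta + 1$, let $\gamma_0 := \mu_0 := \theta_\zeta$. In both cases, some scaffold bounded by $\mu_0$ reaches $\gamma_0$. In the first case this is Example \ref{base-ex}. In the second, apply the induction hypothesis to an $\omega$-sequence cofinal in $\theta_\zeta$ and use Lemma \ref{limit-lem}.

  Let $\gamma_{n + 1} := \beth_{\gamma_n} + 1$ and $\mu_{n + 1} := \beth_{\mu_n^+}$. By Lemma \ref{succ-lem}, each $\gamma_n$ is reached by a scaffold bounded by $\mu_n$. Each $\mu_n$ is less than $\theta_\xi$. Finally, $\sup_n \gamma_n$ is a beth fixed point greater than $\gamma_0$, so it is at least $\theta_\xi$.
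\end{proof}

\section{Spectra inside the gap}\label{spectrum-sec}

In this section we hang forests on a scaffold and count them. By a \emph{tree} we mean a rooted tree of height at most $\omega$ with no infinite branch. Leaves have rank zero, the rank of any other node is the least ordinal above the ranks of its children, and the rank of the tree is that of its root. The following count is well-known.

\begin{lem}\label{tree-lem}
  Let $\lambda = \aleph_\alpha$ with $\alpha$ infinite, and let $\beta$ be an infinite ordinal. Up to isomorphism, there are at least $\min (2^\lambda, \beth_\beta (|\alpha|))$ trees of rank at most $\beta$ and size at most $\lambda$.
\end{lem}
\begin{proof}
  For any ordinal $\zeta$, let $t_\zeta$ be the number of trees of rank at most $\zeta$ and size at most $\lambda$. We show by induction that $t_{1 + \zeta} \ge \min (2^\lambda, \beth_\zeta (|\alpha|))$. This suffices, as $1 + \beta = \beta$.

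  Varying the number of children of the root gives $t_1 \ge |\alpha|$. Limit steps hold because $t_\zeta$ is non-decreasing in $\zeta$. For the successor step, fix $\min (t_{1 + \zeta}, \lambda)$ pairwise non-isomorphic trees counted by $t_{1 + \zeta}$. Putting any subfamily of them under a new root, we get $t_{1 + \zeta + 1} \ge 2^{\min (t_{1 + \zeta}, \lambda)}$. If $t_{1 + \zeta} \ge \lambda$, this is $2^\lambda$. If not, the induction hypothesis gives $t_{1 + \zeta} \ge \beth_\zeta (|\alpha|)$, so $t_{1 + \zeta + 1} \ge \beth_{\zeta + 1} (|\alpha|)$.
\end{proof}

\begin{lem}\label{forest-lem}
  Let $\s$ be a scaffold bounded by $\mu$ that reaches $\beta + 1$, where $\beta$ is infinite. There is an inductive class $K_\s$ such that, whenever $\lambda = \aleph_\alpha$ and $|\alpha| \ge \mu$:
  $$
  \min (2^\lambda, \beth_\beta (|\alpha|)) \le I (K_\s, \lambda) \le \beth_{\mu^+} (|\alpha|).
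  $$
\end{lem}
\begin{proof}
  Write $\s = (K, \Sigma, P)$. We apply Section \ref{erase-sec} to $K_1 := K \times \Kset \times \Kset$, the key $\Sigma$, and $L_0 := \{E, F\}$. Let $K^+$ consist of the $(M \sqcup A \sqcup B, E, F)$ such that $M$ omits $\Sigma$ and:
  \begin{enumerate}
    \item $E$ is the graph of a function from $A$ to $A$, and every element of $A$ is sent to a fixed point by some finite iterate of $E$.
    \item $F$ is the graph of a function from $A$ into $P (M)$.
    \item $F (a) < F (E (a))$ whenever $E (a) \neq a$.
  \end{enumerate}
  Thus $A$ is a disjoint union of trees, whose roots are the fixed points of the parent function $E$. The nodes are labeled by $F$, with labels decreasing away from the roots. The set $B$ only serves to adjust the cardinality. As in the proof of Lemma \ref{succ-lem} (closing small subsets of $A$ under $E$), $K^+$ is admissible. Let $K_\s := K_1[K^+]$, which is inductive by Theorem \ref{erase-thm}.

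  \begin{itemize}
    \item \underline{Lower bound}: Fix $M$ omitting $\Sigma$ such that $P (M)$ has order type greater than $\beta$. Fix $B$ of size $\lambda$. Let $(A, E)$ be any tree of rank at most $\beta$ and size at most $\lambda$, and label each node of rank $\zeta$ by the $\zeta$th element of $P (M)$. This gives a member of $K_\s$ of size $\lambda$. By Lemma \ref{iso-lem}, non-isomorphic trees give non-isomorphic models. Now apply Lemma \ref{tree-lem}.

    \item \underline{Upper bound}: Note that there are $|\alpha|$ cardinals that are at most $\lambda$. By Lemma \ref{iso-lem}, a model in which $M$ realizes $\Sigma$ is determined by the isomorphism type of $M$ and the cardinals $|A|$ and $|B|$. So there are at most $2^{|\alpha|}$ such models of size $\lambda$.

      To count the others, let $f_\zeta$ be the number of forests of size at most $\lambda$ with decreasing labels in the ordinal $\zeta$, up to label-preserving isomorphism. A tree whose root has label $\eta$ is determined by a (possibly empty) forest with labels in $\eta$. A forest is determined by how many times each tree occurs in it. Hence:
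      $$
      f_\zeta \le |\alpha|^{\sum_{\eta < \zeta} f_\eta}.
      $$
      Since $|\zeta| \le \beth_\zeta (|\alpha|)$, induction gives $f_\zeta \le \beth_{\zeta + 1} (|\alpha|)$. There are at most $2^\mu$ isomorphism types of $M$ omitting $\Sigma$, and for each of them the order type of $P (M)$ is less than $\mu^+$. So at most $2^\mu \cdot |\alpha| \cdot \beth_{\mu^+} (|\alpha|) = \beth_{\mu^+} (|\alpha|)$ models of size $\lambda$ come from $K^+$.
  \end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}]
  By assumption, $\theta = \theta_\xi$ for some $\xi < \omega_1$. Let $\seq{\beta_n : n < \omega}$ be a sequence of infinite ordinals cofinal in $\theta$. By Theorem \ref{reach-thm}, there is a scaffold $\s_n$ that reaches $\beta_n + 1$ and is bounded by some $\mu_n < \theta$. Let $K^\ast := \sum_n K_{\s_n}$.

  Let $\alpha \ge \theta$ and $\lambda := \aleph_\alpha$. We have $|\alpha| \ge \mu_n$ and $\mu_n^+ < \theta$ for all $n$. So Lemma \ref{forest-lem} gives:
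  $$
  \sup_n \min (2^\lambda, \beth_{\beta_n} (|\alpha|)) \le I (K^\ast, \lambda) \le \sum_n \beth_{\mu_n^+} (|\alpha|) \le \beth_\theta (|\alpha|).
  $$
  The left hand side is $\min (2^\lambda, \beth_\theta (|\alpha|))$. Also $I (K^\ast, \lambda) \le 2^\lambda$, since the language is countable. Therefore $I (K^\ast, \lambda) = \min (2^\lambda, \beth_\theta (|\alpha|))$.

  Let $K := (K^\ast)^\circ$ be given by Theorem \ref{ap-thm}. One extra model does not change an infinite count, so $K$ has the same number of models in $\lambda$. It also has all the other required properties.
\end{proof}

\begin{cor}\label{gch-cor}
  Assume GCH. There is an AEC $K$ with $\LS (K) = \aleph_0$ such that $\beth_{(2^{\aleph_0})^+} (|\alpha|) < I (K, \aleph_\alpha) < \aleph_\alpha$ for unboundedly many $\alpha$. In particular, Conjecture \ref{gap-conj} fails.
\end{cor}
\begin{proof}
  Let $\theta$ and $K$ be as in Theorem \ref{main-thm}. Let $\kappa \ge \theta$ be a cardinal and let $\alpha := \kappa^+$. Then $|\alpha| = \aleph_\zeta$ for some $\zeta \le \kappa + 1$. By GCH, $\beth_\theta (|\alpha|) = \aleph_{\zeta + \theta}$, and this is less than $\aleph_\alpha$ because $\zeta + \theta < \kappa^+$. So $I (K, \aleph_\alpha) = \beth_\theta (|\alpha|) < \aleph_\alpha$. The other inequality holds because $(2^{\aleph_0})^+ < \theta$.
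\end{proof}

\begin{remark}
  To refute Conjecture \ref{gap-conj}, it is enough that $\beth_{\theta_0} (|\alpha|) < 2^{\aleph_\alpha}$ for unboundedly many $\alpha$. By Remark \ref{arith-rmk}, some hypothesis of this kind is needed.
\end{remark}

\begin{remark}
  Of the structural hypotheses in the categoricity transfer of \cite{vasey-part1}, our examples have amalgamation and full tameness and shortness. We do not know whether Conjecture \ref{gap-conj} holds when the remaining one, the existence of primes, is assumed as well.
\end{remark}

\section{Non-absoluteness in universal classes}\label{ch-sec}

We turn to Theorem \ref{ch-thm}. A sentence of $L_{\omega_1, \omega}$ is \emph{universal} if it consists of finitely many universal quantifiers followed by a quantifier-free formula. Its models form a universal class. In this section the language has function symbols. Each of them has an intended domain, defined without quantifiers, and is required to return its first argument outside that domain. For a vector space $V$, we write $V^{(\omega)}$ for the space of sequences $\seq{w (n) : n < \omega}$ from $V$ that are eventually zero.

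\begin{defin}\label{psi-def}
  The language of $\psi$ has unary predicates $R$, $V$, $B$, $C$, $Y$, $X_s$ (for $s \in \fct{<\omega}{2}$), and $P_n$ (for $n < \omega$), a constant $0$, and symbols for the functions mentioned below. The sentence $\psi$ says:
  \begin{enumerate}
    \item $R$, $V$, $B$, $Y$, and the $X_s$ partition the universe. Also $C \subseteq B$ and $P_n \subseteq R$.
    \item Any two elements of $R$ are separated by some $P_n$. We accordingly identify $R$ with a subset of $\fct{\omega}{2}$.
    \item $(V, +, 0)$ is a vector space over $\Ftwo$.
    \item Unary functions assign to each element of $X_s$ a pair $(b, r) \in B \times R$. We write $X (b, r, s)$ for the fiber of $X_s$ over $(b, r)$.
    \item Unary functions assign to each element of $Y$ a triple $(b, r, r') \in B \times R \times R$ with $r <_{\mathrm{lex}} r'$. We write $Y (b, \{r, r'\})$ for the fiber over it.
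    \item\label{psi-6} $V$ acts simply transitively on each non-empty $X (b, r, s)$. There are functions for the action and for the difference of two elements of the same fiber.
    \item\label{psi-7} $V^{(\omega)}$ acts simply transitively on each non-empty $Y (b, \{r, r'\})$. For each $n$, there are functions for the action of the $n$th summand and for the $n$th coordinate of the difference of two elements of the same fiber.
    \item\label{psi-8} For each $n$ there is a ternary function $e_n$ with values in $V$. Its domain consists of the $(y, x, x')$ such that, for some $b$ and $r <_{\mathrm{lex}} r'$:
      $$
      y \in Y (b, \{r, r'\}), \quad x \in X (b, r, r' \rest n), \quad x' \in X (b, r', r \rest n).
      $$
      For all $w \in V^{(\omega)}$ and $v, v' \in V$, it satisfies:
      $$
      e_n (y + w, x + v, x' + v') = e_n (y, x, x') + w (n) + v + v'.
      $$
  \end{enumerate}
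\end{defin}

\begin{remark}
  The sentence $\psi$ is universal. Fibers are allowed to be empty, and the difference functions witness transitivity in (\ref{psi-6}) and (\ref{psi-7}). In (\ref{psi-7}), one says with a countable disjunction that for some $k$, the coordinates of $y' - y$ vanish from $k$ on and the first $k$ of them carry $y$ to $y'$. The laws of the action and the equation in (\ref{psi-8}) need only be stated for one or two summands of $V^{(\omega)}$ at a time. So a fixed finite number of variables is enough.
\end{remark}

\begin{defin}
  Let $M \models \psi$ and $b \in B$. A \emph{section over $b$} is a choice of a point $x_{r, s}$ in each non-empty $X (b, r, s)$ and of a point $y_p$ in each non-empty $Y (b, p)$, $p \in [R]^2$. Its \emph{defect} is the partial function $f$ given, for $r <_{\mathrm{lex}} r'$, by:
  $$
  f (\{r, r'\}, n) := e_n (y_{\{r, r'\}}, x_{r, r' \rest n}, x_{r', r \rest n}).
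  $$
  It is defined whenever the three fibers involved are non-empty.
\end{defin}

\begin{remark}\label{data-rmk}
  A section identifies each non-empty fiber over $b$ with $V$ or $V^{(\omega)}$. By (\ref{psi-8}), its defect then determines the functions $e_n$ over $b$. So a model is determined up to isomorphism by the following data: $R \subseteq \fct{\omega}{2}$, $V$, $C \subseteq B$, and, for each $b \in B$, the set of non-empty fibers over $b$ and the defect of one section. Conversely, any such data come from a model.
\end{remark}

\begin{lem}\label{section-lem}
  If $M \models \psi$ and $|R| \le \aleph_1$, then over each $b \in B$ there is a section whose defect is zero wherever it is defined.
\end{lem}
\begin{proof}
  Well-order $R$ in type at most $\omega_1$. By induction on $r$, we choose the points $x_{r, s}$ for all $s$ and the points $y_{\{r, r'\}}$ for all earlier $r'$. List without repetition as $r_0, r_1, \ldots$ the countably many earlier reals $r'$ for which $Y (b, \{r, r'\})$ is non-empty. Pick any $y_k \in Y (b, \{r, r_k\})$. Pick $n_k < \omega$ such that $r_k \rest n_k \neq r_\ell \rest n_k$ for all $\ell < k$. Then the strings $r_k \rest n$, for $n \ge n_k$, are distinct for distinct pairs $(k, n)$.

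  Suppose that $n \ge n_k$ and that both $X (b, r, r_k \rest n)$ and $X (b, r_k, r \rest n)$ are non-empty. The point $x_{r_k, r \rest n}$ has already been chosen. By (\ref{psi-8}), there is a choice of $x_{r, r_k \rest n}$ that makes $e_n$ vanish on these two points and $y_k$. By the choice of the $n_k$, no point is constrained twice. Choose the remaining points $x_{r, s}$ arbitrarily.

  For each $k$, the defect at $(\{r, r_k\}, n)$, computed with $y_k$, can now be non-zero only for $n < n_k$. Adding a suitable $w \in V^{(\omega)}$ to $y_k$ cancels these finitely many values and changes no other. Let $y_{\{r, r_k\}} := y_k + w$.
\end{proof}

We next see that this fails as soon as $R$ is larger.

\begin{defin}
  Fix $R \subseteq \fct{\omega}{2}$ and let $V$ be a vector space over $\Ftwo$. A function $f : [R]^2 \times \omega \to V$ is \emph{trivial} if there is $h : R \times \fct{<\omega}{2} \to V$ such that for each $\{r, r'\} \in [R]^2$, for all but finitely many $n$:
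  $$
  f (\{r, r'\}, n) = h (r, r' \rest n) + h (r', r \rest n).
  $$
  Let $H (V)$ be the space of all functions $[R]^2 \times \omega \to V$ modulo the trivial ones. A linear map $g : V \to V'$ induces by composition a linear map $H (g) : H (V) \to H (V')$.
\end{defin}

\begin{lem}\label{nonzero-lem}
  If $|R| = \aleph_2$ and $V_0$ is the vector space with basis $[R]^2$, then $H (V_0) \neq 0$.
\end{lem}
\begin{proof}
  Let $f (p, n)$ be the basis vector $p$. Suppose that $h$ witnesses that $f$ is trivial. For $r \in R$, let $D (r)$ be the union of all the pairs that occur in the support of some $h (r, s)$. This is a countable subset of $R$. Each pair $\{r, r'\}$ is a sum $h (r, s) + h (r', s')$, so it occurs in the support of one of the two terms. Hence $r' \in D (r)$ or $r \in D (r')$.

  Take $R_0 \subseteq R$ of size $\aleph_1$, and pick $r \in R$ outside $R_0 \cup \bigcup_{r' \in R_0} D (r')$. Then $R_0 \subseteq D (r)$, a contradiction.
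\end{proof}

\begin{proof}[Proof of Theorem \ref{ch-thm}] Let $\psi$ be as in Definition \ref{psi-def}.
  \begin{enumerate}
    \item Assume $2^{\aleph_0} = \aleph_1$. Then Lemma \ref{section-lem} applies to every model. Let the \emph{pattern} of $b \in B$ record whether $b \in C$ and which fibers over $b$ are non-empty. There are at most $2^{\aleph_1}$ patterns. By Remark \ref{data-rmk}, a model is determined by the set $R$, the dimension of $V$, and the number of elements of $B$ with each pattern. So if $|\alpha| \ge 2^{\aleph_1}$:
      $$
      I (\psi, \aleph_\alpha) \le 2^{\aleph_1} \cdot |\alpha| \cdot |\alpha|^{2^{\aleph_1}} \le 2^{|\alpha|}.
      $$

    \item Assume $2^{\aleph_0} > \aleph_1$ and let $\lambda \ge \aleph_2$. Fix $R \subseteq \fct{\omega}{2}$ of size $\aleph_2$. We only consider models with this $R$ in which all fibers are non-empty. In such a model, (\ref{psi-8}) shows that the defects of two sections over $b$ differ by a trivial function. So $b$ has a well-defined class $\xi (b) \in H (V)$. An isomorphism $\sigma$ between two such models fixes each real and carries sections to sections. Hence $\xi (\sigma (b)) = H (\sigma \rest V) (\xi (b))$, and $H (\sigma \rest V)$ is a linear bijection. In particular, the relation $\xi (b) = \xi (b') + \xi (b'')$ on $B$ is invariant under isomorphisms.

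      Let $V_0$ be as in Lemma \ref{nonzero-lem} and fix a non-zero element of $H (V_0)$. Let $V := \bigoplus_{i < \lambda} V_0$, and let $\xi_i \in H (V)$ be the image of that element under the $i$th inclusion. Applying the projections of $V$ onto its summands shows that the $\xi_i$ are linearly independent.

      For a graph $\Gamma$ with vertex set $\lambda$, Remark \ref{data-rmk} gives a model $M_\Gamma$ with this $R$ and $V$ such that:
      \begin{itemize}
        \item $C = \{b_i : i < \lambda\}$, and $\xi (b_i) = \xi_i$.
        \item $B \setminus C$ has one element for each edge $\{i, j\}$ of $\Gamma$, and its class is $\xi_i + \xi_j$.
      \end{itemize}
      This model has size $\lambda$. By linear independence, $\{i, j\}$ is an edge of $\Gamma$ if and only if $\xi (b) = \xi (b_i) + \xi (b_j)$ for some $b \in B \setminus C$. Therefore $M_\Gamma \cong M_{\Gamma'}$ implies $\Gamma \cong \Gamma'$. There are $2^\lambda$ non-isomorphic graphs of size $\lambda$, so $I (\psi, \lambda) = 2^\lambda$.
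  \end{enumerate}
\end{proof}

\begin{cor}
  Assume GCH. Then $\psi$ satisfies alternative (\ref{gap-2}) of Conjecture \ref{gap-conj} and not alternative (\ref{gap-1}). After adding $\aleph_2$ Cohen reals, it satisfies (\ref{gap-1}) and not (\ref{gap-2}).
\end{cor}
\begin{proof}
  The extension has the same cardinals, satisfies $2^{\aleph_0} = \aleph_2$, and satisfies $2^\kappa = \kappa^+$ for all uncountable $\kappa$. By the computation in the proof of Corollary \ref{gch-cor}, the two alternatives exclude each other in both models. Now apply Theorem \ref{ch-thm}.
\end{proof}

\end{document}
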